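\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\Dd}{D_{\mathrm{dR}}}
\newcommand{\ps}{\par\smallskip}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\epf}{\ $\square$\par\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
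\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title[Singularities at critical Eisenstein points]{Singularities of the
eigencurve of $\GL_2$ at critical Eisenstein points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it Abstract}: We show that the $p$-adic eigencurve of any tame level $N$ is
a complete intersection at every critical Eisenstein point. Its embedding
dimension $n+1$ there is the order of vanishing of a Dirichlet $L$-function
deprived of its Euler factors at $N$, so the point is smooth exactly when this
zero is simple. We give a presentation of the completed local ring and deduce
that at least $2^n$ irreducible components pass through the point. When primes
are added to the level in a generic way, starting from a smooth point, there
are exactly $2^n$ branches, all smooth.

\section*{Introduction}

Fix a prime $p$ and an integer $N\geq 1$ prime to $p$. Let $\kappa:\CC\to\W$
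be the eigencurve of tame level $\Gamma_1(N)$, built from the Hecke operators
away from $N$. Its critical Eisenstein points are the points $x$ with
$$T_\ell(x)=\psi(\ell)+\tau(\ell)\ell^{k-1},\qquad U_p(x)=\tau(p)p^{k-1},$$
where $k\geq2$ and $\psi,\tau$ are Dirichlet characters (see \S\ref{crit}).
Put $\varepsilon=\psi\tau^{-1}$ and define $n\geq0$ by
\begin{equation}\label{defn}
n+1=\ord_{s=2-k}\Big(L(s,\bar\varepsilon)\prod_{\ell\mid N}
(1-\bar\varepsilon(\ell)\ell^{-s})\Big).
\end{equation}
We prove, with no restriction on $p$, $N$ or $x$, that the completed local ring
of $\CC$ at $x$, with residue field $E$, has the form
$$E[[X,Y_1,\dots,Y_n]]/(Y_1F_1,\dots,Y_nF_n),\qquad F_i(0)=0.$$
Thus $\CC$ is always a complete intersection at $x$, and it is smooth there if
and only if $n=0$. One has $n=0$ for $k\geq3$, while $n$ takes every value for
$k=2$. In weight two $X$ is the weight variable, so $\kappa$ is \'etale at $x$
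as soon as $\CC$ is smooth there. At least $2^n$ irreducible components of $\CC$
meet at $x$, and this bound is optimal for every $n$. The precise statements are
Theorems \ref{equations} and \ref{generic} and their corollaries.\ps

Bella\"iche and Chenevier \cite{BC} proved smoothness for $N=1$. Bella\"iche
\cite{Be} extended this to the new Eisenstein series of level prime to $p$ which
are {\it decent}, a condition that is restrictive only in weight two.
Bella\"iche and Dasgupta \cite[Thm.~4.6]{BD} treated the corresponding old
points under a condition on the added primes, and Majumdar \cite{Ma} treated
$E_2$ in prime level and some series of level $\ell^2$. All these points have
$n=0$. In the other direction, it is observed in \cite{Ma} and \cite{BD} that
$E_2$ is a singular point in level $\ell_1\ell_2$, because two old components
meet there. Smoothness at the indecent new Eisenstein series is left open in
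\cite[\S1]{BD}. Our criterion decides it in all cases, and shows for instance
that it fails in level $117$.\ps

The upper bound for the tangent space comes from the method of \cite{BC}. The
main task is to show that $\CC$ is as large as this bound allows, although no
Eisenstein family passes through $x$. As in \cite[\S6]{BC}, we compare $x$ with
its ordinary twin $y$, which has weight $0$ when $k=2$. Inertia at the primes
$\ell\mid N$ with $\varepsilon(\ell)=1$ gives coordinates at both points, and
each coordinate satisfies the usual level-raising equation. At $y$, the constant
terms of an Eisenstein family and the Wiles--Lenstra criterion show that there
are no further equations. This use of constant terms goes back to Ribet
\cite{Ri}; for its combination with the numerical criterion see \cite{SW},
\cite{CE}, \cite{WWE} and, on the eigencurve in weight one, \cite{BDP}. We then
show that the operator $\theta$ sees the socle of the fibre of $\kappa$ at $y$.
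This forces the fibres at $x$ and $y$ to agree, and the presentation at $x$
follows by flatness.\ps

Two questions are not settled here. For $k\geq3$, \'etaleness of $\kappa$ at $x$
still depends on the conjectural non-vanishing of a $p$-adic $L$-value
(\cite[\S6]{BC}, \cite[\S1]{BD}). For $k=2$, we obtain the exact number of
branches for generic levels only.\ps

\medskip
{\small{\sc Notation}}: We fix embeddings of $\overline\Q$ in $\mathbb C$ and in
each $\overline\Q_\ell$. All spaces are taken over a finite extension $E$ of
$\Q_p$ containing the values of $\psi$ and $\tau$. Let $G$ be the Galois group
of the maximal extension of $\Q$ unramified outside $Np\infty$. Let
$G_\ell\supset I_\ell$ be the local Galois and inertia groups, and fix a
geometric Frobenius $\Fr_\ell\in G_\ell$. Dirichlet characters, products
included, are primitive unless otherwise stated, and are viewed as Galois
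characters through $\Fr_\ell\mapsto\psi(\ell)$. The $p$-adic cyclotomic
character is $\omega$, and $\omega^{-1}$ has Sen weight $1$. We write $\unr(u)$
for the unramified character of $G_p$ sending $\Fr_p$ to $u$. Cohomology is
continuous.

\section{Review of $\CC$}

\subsection{}\label{constr}
Let $\W$ be the space of continuous characters of $\Z_p^*$. Let $\HH$ be the
polynomial $E$-algebra on $U_p$, the $T_\ell$ for $\ell\nmid Np$, and the
diamond operators modulo $N$. The curve $\CC=\CC_N$ is constructed in \cite{CM}
and \cite{Bu}. Locally, it is the spectrum of the image of $\HH\otimes\OO(U)$ in
the endomorphisms of a finite projective module of families of overconvergent
forms over an affinoid $U\subset\W$. It has pure dimension one and is reduced
\cite[Prop.~3.9]{Ch}.

For $z\in\CC(E)$, let $\OO_z$ be the rigid local ring and $A_z$ its completion,
which is again reduced. Let $w$ be the function on $\W$ sending a character to
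its derivative at $1$. Then $X=w-w(\kappa(z))$ is a coordinate at $\kappa(z)$,
and we put $\Lambda=E[[X]]$. By construction $A_z$ is a finite free
$\Lambda$-algebra generated by the image of $\HH$. Its rank is the {\it degree}
of $\kappa$ at $z$. It acts faithfully on a finite free $\Lambda$-module $M_z$,
and $M_z/XM_z$ is the generalized eigenspace of $z$ in the overconvergent forms
of weight $\kappa(z)$.

\subsection{}\label{forms}
We use the following standard facts (\cite{Co1}, \cite{Co2}, \cite{CM},
\cite{Bu}). In an integer weight we allow any nebentypus at $p$.\ps

(a) A form of integer weight $j$ and slope $<j-1$ is classical. So if $z$ has
integer weight, the classical points of large weight are Zariski dense in a
basis of affinoid neighbourhoods of $z$. They are cuspidal if $z$ has positive
slope.\ps

(b) After division by an Eisenstein family of tame level one and constant term
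$1$, a family over a small disc $U$ is a function on $U\times Z$ with a
prescribed character under the diamond operators at $p$. Here $Z$ is an affinoid
neighbourhood of the component of the ordinary locus containing $\infty$. Up to
these diamond operators, the cusps in $Z$ are the $\gamma\infty$ with
$\gamma\in\Gamma_1(p^m)$, for any fixed large $m$. The values at these cusps
are the {\it constant terms} of the family. They lie in $\OO(U)$ after a finite
extension of scalars, and they specialize to the usual constant terms of
classical forms. The family is {\it cuspidal} if they all vanish. Restriction to
the cusps is surjective because $U\times Z$ is affinoid. Hence, if all constant
terms of a family $\EE$ are divisible by $X^n$, there is a family $\FF$ such
that $\EE-X^n\FF$ is cuspidal.\ps

(c) Cuspidality is preserved by $\HH$ and by the projector onto slope zero. An
ordinary cuspidal family specializes to a classical cusp form in each integer
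weight $\geq2$, as $U_p$ is topologically nilpotent on the constant terms at the
cusps outside $Z$.\ps

(d) The operator $\theta=q\,d/dq$ sends overconvergent forms of weight $0$ to
overconvergent forms of weight $2$ with the same nebentypus. One has
$T_\ell\theta=\ell\,\theta T_\ell$ and $U_p\theta=p\,\theta U_p$.

\subsection{}
There is a continuous odd pseudo-character $T:G\to\OO(\CC)$ of dimension two
with $T(\Fr_\ell)=T_\ell$ for $\ell\nmid Np$. Its determinant $\delta$ satisfies
$\delta(\Fr_\ell)=\langle\ell\rangle\kappa(\ell)\ell^{-1}$. At each point $z$ it
is the trace of a semisimple representation $\rho_z$. The diamond operators are
locally constant, so $A_z$ is generated over $\Lambda$ by $T(G)$ and $U_p$, and
$\delta$ is constant modulo $X$.

\section{Review of the Mazur--Wiles method and of the numerical criterion}

\subsection{}\label{MW}
Suppose that $T$ specializes at $z\in\CC(E)$ to $\chi_1+\chi_2$, and that
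$\chi=\chi_2/\chi_1$ is non-trivial on $G_p$. Write $\OO=\OO_z$, let $\m$ be its
maximal ideal, and let $K=\prod K_j$ be its total ring of fractions. Being odd,
$T$ is the trace of a representation $\rho=(\rho_j):G\to\GL_2(K)$ with all
$\rho_j$ semisimple. Fix $g_p\in G_p$ with $\chi(g_p)\neq1$. As $\OO$ is
henselian, $\rho(g_p)$ has eigenvalues $\lambda_i\in\OO$ lifting $\chi_i(g_p)$.
In a corresponding eigenbasis $e_1,e_2$, write
$\rho=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Let $B$ and
$C$ be the $\OO$-modules spanned by $b(G)$ and $c(G)$. The following is proved
in \cite[\S2]{BC}.

\begin{prop}\label{gma}
The functions $a$ and $d$ take values in $\OO$ and lift $\chi_1$ and $\chi_2$.
One has
$$a(g)=\frac{T(g_pg)-\lambda_2T(g)}{\lambda_1-\lambda_2},\qquad
b(g)c(h)=a(gh)-a(g)a(h)\in\m.$$
The ideal $BC$ is the reducibility ideal of $T$. The module $B$ is finitely
generated, and $u\mapsto\chi_2^{-1}\cdot(u\circ b)$ induces an injection
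$\Hom_\OO(B,E)\to H^1(G,\chi^{-1})$.
\end{prop}

By these formulas $a(g)$, $d(g)$ and $b(g)c(h)$ are functions on one fixed
affinoid neighbourhood of $z$, and they depend continuously on $g$ and $h$.

\subsection{}
We also need the criterion of Wiles and Lenstra \cite[Criterion I]{dSRS}.

\begin{prop}\label{numerical}
Let $R\to A\overset{\lambda}{\to}\Lambda$ be surjections of complete noetherian
local $\Lambda$-algebras, with $A$ finite and free. Let $I_R$ be the kernel of
$R\to\Lambda$, and assume that $\mathfrak c=\lambda(\Ann_A\ker\lambda)$ is
non-zero. Then
$\mathrm{length}(I_R/I_R^2)\geq\mathrm{length}(\Lambda/\mathfrak c)$. In case of
equality, $R\to A$ is an isomorphism of complete intersections.
\end{prop}

\section{Eisenstein points of $\CC$}

\subsection{Critical points}\label{crit}
Let $k\geq2$, and let $\psi,\tau$ be Dirichlet characters with
$\psi\tau(-1)=(-1)^k$. Assume that $\tau$ is unramified at $p$, and that the
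prime-to-$p$ part of the product of the two conductors divides $N$. We exclude
the single case $(k,\psi,\tau,N)=(2,1,1,1)$. Then the eigenvalues given in the
introduction are those of a classical Eisenstein series of tame level $N$
\cite[\S4.7, Ch.~7]{Mi}, and they define the {\it critical Eisenstein point}
$x\in\CC(E)$. Its weight is $u\mapsto u^k\psi_p(u)$, where $\psi_p$ is the
$p$-part of $\psi$. In the notation of \S\ref{MW} we take
$$\chi_1=\tau\omega^{1-k},\qquad\chi_2=\psi,\qquad\chi=\varepsilon\omega^{k-1}.$$

If $k\geq3$, formula (\ref{defn}) gives $n=0$. If $k=2$, put
$$\Sigma=\{\ell\mid N:\ \varepsilon(\ell)=1\},$$
so that $\psi=\tau$ on $G_\ell$ for $\ell\in\Sigma$. When $\varepsilon\neq1$,
let $\Sigma'=\Sigma$. When $\varepsilon=1$, the set $\Sigma$ consists of all the
primes dividing $N>1$; we choose $\ell_0\in\Sigma$ and let
$\Sigma'=\Sigma\setminus\{\ell_0\}$. In both cases $n=|\Sigma'|$, since
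$L(s,\bar\varepsilon)$ has a simple zero at $0$ for even $\varepsilon\neq1$,
while $\zeta(0)\neq0$.

\subsection{The ordinary twin in weight two}\label{twin}
Assume $k=2$. Let $U$ be a small disc of weights
$u\mapsto\psi_p(u)\exp(X\log_pu)$ around $X=0$, and let $M$ be the finite free
$\OO(U)$-module of ordinary families over $U$. Let $N_1$ be the least common
multiple of the conductor of $\tau$ and the primes of $\Sigma$. Let $\tau'$ be
the possibly imprimitive character modulo $N_1$ induced by $\tau$. Let $N_2$ and
$N_\varepsilon$ be the conductors of $\psi$ and $\varepsilon$. The prime-to-$p$
part of $N_1N_2$ divides $N$, and $N_2/N_\varepsilon$ is a $p$-adic unit.

\begin{prop}\label{family}
There are $\EE,\FF\in M$ such that $\EE-X^n\FF$ is cuspidal and
$$a_m(\EE)=\sum_{d\mid m,\ p\nmid d}\psi(d)\tau'(m/d)\,d^{-1}\exp(X\log_pd)
\qquad(m\geq1).$$
\end{prop}

\pf Let $j>2$ be a multiple of $2(p-1)$ such that $X=j$ lies in $U$. Write $W$
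for Gauss sums and $q=e^{2\pi i\zeta}$. By \cite[\S7.1]{Mi},
$$\sum_{(\mu,\nu)\neq(0,0)}\frac{\tau'(\mu)\bar\psi(\nu)}{(\mu N_2\zeta+\nu)^j}
=\frac{2(-2\pi i)^jW(\bar\psi)}{N_2^j\,(j-1)!}\,E_j(\zeta),$$
where $E_j$ has weight $j$, level $N_1N_2$, character $\psi\tau$, and
$a_m(E_j)=\sum_{d\mid m}\psi(d)\tau'(m/d)d^{j-1}$.

Apply $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)
\in\mathrm{SL}_2(\Z)$ to the left side. The constant term comes from the pairs
$(\mu N_2,\nu)=h(-c,a)$ with $h\neq0$ prime to $N_2$. It is zero unless
$N_2\mid c$, and then it equals
$$2\,\tau'(-c/N_2)\,\bar\psi(a)\,L(j,\bar\varepsilon)
\prod_{\ell\mid N_1N_2}(1-\bar\varepsilon(\ell)\ell^{-j}).$$
Put $E_j^{\ord}(\zeta)=E_j(\zeta)-\psi(p)p^{j-1}E_j(p\zeta)$, and suppose
$p\mid c$. The constant term of $E_j(p\zeta)$ at $\gamma$ is that of $E_j$ at
$\left(\begin{smallmatrix}a&pb\\c/p&d\end{smallmatrix}\right)$. So passing to
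$E_j^{\ord}$ multiplies the constant term by $1-\varepsilon(p)p^{j-1}$. By the
functional equation
$$L(j,\bar\varepsilon)=\frac{(-2\pi i)^jW(\bar\varepsilon)}
{2N_\varepsilon^j\,(j-1)!}\,L(1-j,\varepsilon),$$
we get, with a constant $C_\gamma$ independent of $j$,
\begin{equation}\label{const}
a_0(E_j^{\ord}|\gamma)=C_\gamma\,(N_2/N_\varepsilon)^j\,L_p(1-j,\varepsilon)
\prod_{\ell\mid N_1N_2,\ \ell\neq p}(1-\bar\varepsilon(\ell)\ell^{-j}).
\end{equation}
The Kubota--Leopoldt function $L_p(1-X,\varepsilon)$ is analytic at $X=0$ if
$\varepsilon\neq1$, and has a simple pole if $\varepsilon=1$. Each
$\ell\in\Sigma$ contributes the factor $1-\exp(-X\log_p\ell)$. Hence the right
side of (\ref{const}) is the value at $j$ of an analytic function on $U$
divisible by $X^n$.

In particular there is a series $\EE\in\OO(U)[[q]]$, with the stated
coefficients, that specializes to every $E_j^{\ord}$. It is linearly dependent
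on a basis of $M$ at infinitely many points of $U$, so a non-zero multiple of it
lies in $M$. The $q$-expansion map is injective on each fibre of $M$, so $M$ is
saturated in $\OO(U)[[q]]$. Thus $\EE\in M$. By (\ref{const}) all its constant
terms are divisible by $X^n$. Now take $\FF$ from \S\ref{forms}(b) and project
it onto slope zero.\epf

The family $\EE$ is an eigenvector for $\HH$, with $U_p=\tau(p)$. Let
$y\in\CC(E)$ be its point at $X=0$. At $y$ we apply \S\ref{MW} to the characters
$\tau$ and $\psi\omega$, in this order, so that $\chi$ is the same as at $x$.
The eigenvalues of $\EE$ define $\lambda:A_y\to\Lambda$, and
\begin{equation}\label{lambdaT}
\lambda\circ T=\tau+\psi\omega\exp(-X\log_p\omega).
\end{equation}

\section{The tangent space of $\CC$ at critical Eisenstein points}

\subsection{Galois cohomology}
Let $\Sel\subset H^1(G,\chi)$ be the space of classes whose restriction to $G_p$
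lies in the Bloch--Kato subspace $H^1_f(G_p,\chi)$. No condition is imposed at
the primes dividing $N$.

\begin{prop}\label{coh}
i) The restriction $H^1(G,\chi^{-1})\to H^1(G_p,\chi^{-1})$ is an isomorphism of
lines, and a non-zero class defines an extension which is not de Rham. For
$\ell\mid N$, $H^1(G_\ell,\chi^{-1})=0$.\ps
ii) $\dim_E\Sel=n+1$.\ps
iii) If $k=2$, a class in $H^1(G,\chi)$ which is trivial on $G_p$ and on
$G_\ell$ for all $\ell\in\Sigma'$ is zero.
\end{prop}

\pf By Soul\'e's theorem, $H^2(G,\varepsilon\omega^j)=0$ for $j\geq2$
(\cite{So}, and \cite{DF} for $p=2$). At every prime, $\chi^{-1}$ is locally
different from $1$ and $\omega$. So its local $H^1$ vanishes at $\ell\neq p$ and
is a line at $p$. By Poitou--Tate duality, the kernel of the restriction in i)
is then dual to a subspace of $H^2(G,\chi\omega)=0$. The source is non-zero by
the Euler characteristic formula, since $\chi$ is odd. Finally
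$H^1_g(G_p,\chi^{-1})=0$ by \cite[\S3]{BK}. This proves i).

If $k\geq3$, then $H^2(G,\chi)=0$ and $H^1_f(G_p,\chi)=H^1(G_p,\chi)$, so $\Sel$
is a line. Let $k=2$, and let $L$ be the real cyclic field cut out by
$\varepsilon$. Kummer theory gives
$$H^1(G,\chi)=(\OO_L[1/Np]^*\otimes\varepsilon)^{\Gal(L/\Q)},\qquad
\Sel=(\OO_L[1/N]^*\otimes\varepsilon)^{\Gal(L/\Q)},$$
and ii) is Dirichlet's unit theorem. The valuations of a class above a prime
$\ell$ vanish if $\varepsilon(\ell)\neq1$, or if the class is trivial on
$G_\ell$. So for $\varepsilon\neq1$ a class as in iii) comes from $\OO_L^*$. It
is then zero by Leopoldt's conjecture for $L$, proved by Brumer \cite{Br}. For
$\varepsilon=1$ it is a multiple of the class of $\ell_0$, and it is zero
because $\log_p\ell_0\neq0$.\epf

\subsection{}\label{cv}
Let $z=x$, or let $k=2$ and $z=y$. Denote by $G'$ the commutator subgroup of
$G$. A cocycle with values in $\chi^{\pm1}$ vanishes on $G'$ if and only if it
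is a coboundary. So we may fix $g_0\in G'$ at which the non-zero classes of
$H^1(G,\chi^{-1})$ do not vanish. Proposition \ref{gma} and Nakayama's lemma
give $B=\OO\,b(g_0)$.

A tangent vector at $z$ is a local $E$-homomorphism $v:\OO\to E[\eta]$, where
$\eta^2=0$. We write $v(f)=f(z)+\eta\,\partial_vf$, and set
$$c_v(g)=a(g)(z)^{-1}\,\partial_v\big(b(g_0)c(g)\big).$$
From $c(gh)=c(g)a(h)+d(g)c(h)$ we see that $c_v$ is a continuous cocycle with
values in $\chi$. It vanishes at $g_p$. So if its class is trivial on $G$, or on
$G_p$, then $c_v$ vanishes identically on that group. Note that $c_v=0$ if and
only if $v(BC)=0$.

\begin{thm}\label{tangent}
The map $v\mapsto c_v$ embeds the tangent space of $\CC$ at $x$ in $\Sel$, and
$\partial_vX=0$ if and only if $c_v$ is trivial on $G_p$. The reducibility
ideals of $T$ and of $T_{|G_p}$ in $\OO_x$ are $\m$ and $(X)$.
\end{thm}

For $N=1$ this is contained in \cite[Th.~1 and 2]{BC}. We shall see in Corollary
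\ref{smooth} that the embedding is onto.

At $x$ all the $\rho_j$ are irreducible, by \S\ref{forms}(a). So
$b(g_0)\in K^*$, and we rescale $e_2$ to get $b(g_0)=1$. Then $\rho$ takes
values in $\GL_2(\OO_x)$, and its reduction $\bar\rho$ is a non-split extension
of $\chi_2$ by $\chi_1$. By Proposition \ref{coh} i),
$\Dd(\bar\rho)=\Dc(\chi_1)$ is a line. As in the proof of \cite[Lemme 6]{BC},
$\rho$ comes from a continuous representation over a small affinoid
neighbourhood $\Omega$ of $x$. By density of the classical points, its Sen
weights are $0$ and $k-1+X$.

In the next two lemmas $Q$ is a non-zero finite-dimensional quotient of $\OO_x$,
and $V=\rho_{|G_p}\otimes Q$. The first is a form of Kisin's theorem \cite{Ki}.
We include a proof because $\psi$ may be ramified at $p$.

\begin{lemma}\label{period}
$\Dd(V)=\Dc(V)^{\varphi=U_p}$, and this $Q$-module is free of rank one.
\end{lemma}

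\pf Let $D$ be the $(\varphi,\Gamma)$-module of $\rho_{|G_p}$ over $\Omega$,
with $\varphi$ multiplied by $U_p^{-1}$. By \cite[Thms.~4.4.3 and 4.4.5]{KPX},
its cohomology is computed, compatibly with base change, by a complex
$P^0\to P^1\to P^2$ of finite projective $\OO(\Omega)$-modules. After base
change to a finite-dimensional algebra, $H^0$ is
$\Fil^0\cap\Dc^{\varphi=U_p}$ \cite{Ber}. At $x$ this is a line. Shrinking
$\Omega$, we may assume that the $P^i$ are free and that the differentials
vanish at $x$. Then $P^0$ has rank one. At the classical cuspidal points $H^0$
is non-zero \cite[Thm.~6.3]{Ki}, so $P^0\to P^1$ vanishes there, hence
everywhere. Therefore $\Dc(V)^{\varphi=U_p}$ contains a free module of rank one.
On the other hand $V$ is a successive extension of copies of $\bar\rho$, so
$\dim_E\Dd(V)\leq\dim_EQ$.\epf

\begin{lemma}\label{local}
One has $X=0$ in $Q$ if and only if $c(G_p)=0$ in $Q$. In that case
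$a_{|G_p}=\omega^{1-k}\unr(p^{1-k}U_p)$ in $Q$.
\end{lemma}

\pf Suppose $c(G_p)=0$ in $Q$; here we follow \cite[\S5.4]{BC}. Then $V$ is an
extension of the character $d$ by the character $a$. Since $d$ is a successive
extension of copies of $\psi$, we have $\Dc(d)^{\varphi=U_p}=0$. By Lemma
\ref{period}, $a$ is crystalline, so its Sen weight is $k-1$. This is a root of
the Sen polynomial of $V$, whence $(k-1)X=0$.

Conversely, suppose $X=0$ in $Q$. Then $V$ is Hodge--Tate with weights $0$ and
$k-1$, each of multiplicity $\dim_EQ$. By Tate's theorem,
$\mathbb C_p(j)\otimes V$ has no cohomology for $j\geq k$. Hence
$\Fil^{k-1}\Dd(V)\simeq(\mathbb C_p(k-1)\otimes V)^{G_p}$ has dimension
$\dim_EQ$, and by Lemma \ref{period} it equals $\Dc(V)^{\varphi=U_p}$. For the
crystalline character $\mu=\omega^{1-k}\unr(p^{1-k}U_p)$, it follows that
$$(V\otimes\mu^{-1})^{G_p}=\Fil^0\cap\Dc(V\otimes\mu^{-1})^{\varphi=1}$$
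is free of rank one. A generator lies in $Qe_1$, because $\mu(g_p)-\lambda_2$ is
a unit. So $G_p$ acts on $Qe_1$ through $\mu$.\epf

\begin{lemma}\label{rigid}
Let $z$ be as in \S\ref{cv}, and let $v$ be a tangent vector at $z$ with
$\partial_vX=0$. Then $c_v$ vanishes on $G_p$. If $c_v=0$, then $v=0$.
\end{lemma}

\pf At an ordinary classical point $z'$ of weight $\geq2$, the restriction of
$\rho_{z'}$ to $G_p$ contains $\unr(U_p(z'))$ as a subrepresentation \cite{Wi}.
By density, near $y$ we have $b(g)c(h)=0$ and $a(h)=\unr(U_p)(h)$ for $g\in G$
and $h\in G_p$. This gives the first assertion at $y$, and Lemma \ref{local}
gives it at $x$.

If $c_v=0$, then $v\circ a$ and $v\circ d$ are characters of $G$. By the
formulas for $a_{|G_p}$, the homomorphism $\partial_v\log a:G\to E$ is
unramified at $p$. It is therefore zero, by class field theory. The same
formulas give $\partial_vU_p=0$. Since $\delta$ is constant modulo $X$, we also
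get $\partial_vd=0$. Thus $\partial_v$ kills $X$, $U_p$ and $T(G)$.\epf

\subsection{}
We now prove Theorem \ref{tangent}. Let $v\neq0$ be a tangent vector at $x$. The
criterion for $\partial_vX=0$ is Lemma \ref{local} for $Q=E[\eta]$. Together
with Lemma \ref{rigid}, it shows that $c_v\neq0$. So $v\mapsto c_v$ is injective
and $BC=\m$. The elements $b(G_p)$ generate $\OO_x$ by Proposition \ref{coh} i).
The elements $c(G_p)$ generate $(X)$ by Lemma \ref{local} and Krull's
intersection theorem. This gives the reducibility ideal of $T_{|G_p}$.

It remains to check that $c_v\in\Sel$. Let $V'\subset V$ be the inverse image of
$\chi_1\subset\bar\rho$. Then $V'/E\eta e_1$ is an extension of $\chi_1$ by
$\chi_2$ with class $c_v$. A generator of the free module $\Dc(V)$ reduces to a
generator of $\Dc(\bar\rho)=\Dc(\chi_1)$, so it lies in $\Dc(V')$. Hence
$\Dc(V'/E\eta e_1)\to\Dc(\chi_1)$ is onto, which means that $c_v$ is in $H^1_f$
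at $p$.\epf

\section{Equations for $\CC$ in weight two}

\subsection{}\label{tf}
Assume $k=2$. For $\ell\in\Sigma$, choose $\sigma_\ell\in I_\ell\cap\ker\psi$
with non-trivial image in the tame quotient $\Z_p(1)$. Define two global
functions on $\CC$:
$$t_\ell=T(g_0\sigma_\ell)-T(g_0),\qquad
f_\ell=\ell\,T(\Fr_\ell)^2-(1+\ell)^2\delta(\Fr_\ell).$$
If $\alpha,\beta$ are the eigenvalues of $\Fr_\ell$, then
$f_\ell=(\ell\alpha-\beta)(\alpha-\ell\beta)$. Both functions vanish at $x$ and
at $y$. Put $P=\Lambda[[Y_\ell:\ell\in\Sigma']]$.

\begin{thm}\label{equations}
Let $z\in\{x,y\}$. The $\Lambda$-homomorphism $P\to A_z$ given by
$Y_\ell\mapsto t_\ell$ is surjective. For any lifts $F_\ell\in P$ of the
$f_\ell$, it induces an isomorphism
$$P/(Y_\ell F_\ell:\ \ell\in\Sigma')\ \overset{\sim}{\longrightarrow}\ A_z.$$
Moreover $A_x/(X)\simeq A_y/(X)$.
\end{thm}

\begin{lemma}\label{gens}
For $z\in\{x,y\}$ and $\ell\in\Sigma$, one has $t_\ell f_\ell=0$ in $\OO_z$, and
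$\partial_vt_\ell=c_v(\sigma_\ell)$ for every tangent vector $v$. The map
$P\to A_z$ is surjective.
\end{lemma}

\pf Let $\sigma\in I_\ell$. By Grothendieck's monodromy theorem, the eigenvalues
of $\rho_{z'}(\sigma)$ are roots of unity at every point $z'$. So $T(\sigma)$
takes countably many values, and is constant on connected affinoids. Near $z$ we
thus have $T_{|I_\ell}=2\psi$, and $\rho_{z'}(\sigma_\ell)$ is unipotent. If it
is trivial, then $t_\ell(z')=0$. If not, the monodromy operator is non-zero, so
the eigenvalues of $\Fr_\ell$ have ratio $\ell$ and $f_\ell(z')=0$. As $\CC$ is
reduced, $t_\ell f_\ell=0$ near $z$.

Using $T(\sigma_\ell)=2$, we compute
$$t_\ell=(a(g_0)-d(g_0))(a(\sigma_\ell)-1)+c(g_0)b(\sigma_\ell)
+b(g_0)c(\sigma_\ell).$$
The first term lies in $\m^2$. So does the second: indeed
$b(\sigma_\ell)\in\m B$, because $H^1(G_\ell,\chi^{-1})=0$ and
$\chi(\sigma_\ell)=1$. Hence $\partial_vt_\ell=c_v(\sigma_\ell)$.

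The line $H^1(G_\ell,\chi)=H^1(G_\ell,E(1))$ is spanned by the Kummer class of
$\ell$, which does not vanish at $\sigma_\ell$. Suppose that $\partial_v$ kills
$X$ and the $t_\ell$ for $\ell\in\Sigma'$. Then $c_v$ is trivial on these
$G_\ell$, and on $G_p$ by Lemma \ref{rigid}. So $c_v=0$ by Proposition \ref{coh}
iii), and $v=0$ by Lemma \ref{rigid}. This proves surjectivity.\epf

\begin{lemma}\label{aty}
The presentation of Theorem \ref{equations} holds for $z=y$, and $A_y$ is a
complete intersection. There are $h\in\Ann(\ker\lambda)$ and $\FF\in M_y$ with
$h\FF=\EE$.
\end{lemma}

\pf Let $S\subset M$ be the submodule of cuspidal families, and let
$S_y\subset M_y$ be its completion at $y$. No non-zero element of $S$ has the
eigenvalues of $\EE$, since by \S\ref{forms}(c) it would yield a classical cusp
form with reducible Galois representation. By flatness of completion, no
non-zero element of $S_y$ is killed by $\ker\lambda$. Hence every
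$h\in\Ann(\ker\lambda)$ kills $S_y$.

Take $\FF$ as in Proposition \ref{family}, and project it to the direct factor
$M_y$ of $M\otimes\Lambda$. Then $\EE-X^n\FF\in S_y$, so
\begin{equation}\label{hE}
\lambda(h)\,\EE=X^n\,h\FF\qquad\text{for all }h\in\Ann(\ker\lambda).
\end{equation}
Since $a_1(\EE)=1$, the ideal $\mathfrak c=\lambda(\Ann\ker\lambda)$ is
contained in $(X^n)$. It is non-zero because $A_y$ is reduced.

The ring $R=P/(Y_\ell F_\ell)$ surjects onto $A_y$ by Lemma \ref{gens}. By
(\ref{lambdaT}), $\lambda(t_\ell)=0$, and $\lambda(f_\ell)$ is a unit times
$1-\exp(X\log_p\ell)$, hence a unit times $X$. Therefore
$$I_R/I_R^2=\bigoplus_{\ell\in\Sigma'}\Lambda/(\lambda(f_\ell))$$
has length $n$. Proposition \ref{numerical} shows that $R=A_y$ is a complete
intersection and that $\mathfrak c=(X^n)$. Choosing $h$ with $\lambda(h)=X^n$ in
(\ref{hE}) gives $h\FF=\EE$.\epf

\subsection{}
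We now transfer the presentation to $x$. A bar denotes reduction modulo $X$. The
artinian ring $\bar A_y$ is a complete intersection, so its socle is a line,
contained in every non-zero ideal. The element $\bar h$ is killed by the maximal
ideal, and $\bar h\bar\FF=\bar\EE\neq0$. So $\bar h$ spans the socle.

The set of $u\in\bar A_y$ with $\theta(u\bar\FF)=0$ is an ideal, because
$\ker\theta$ is stable under $\HH$. It does not contain $\bar h$, since
$a_1(\theta\bar\EE)=1$. So it is zero. By \S\ref{forms}(d), the map
$u\mapsto\theta(u\bar\FF)$ therefore identifies $\bar A_y$ with an
$\HH$-submodule of $M_x/XM_x$, once $T_\ell$ and $U_p$ are multiplied by $\ell$
and $p$. The action of $\bar A_x$ on this submodule gives a homomorphism
$$\pi:\bar A_x\to\bar A_y,\qquad\pi(T(g))=\omega(g)^{-1}T(g),$$
the formula following from Chebotarev's theorem. As
$\omega(g_0)=\omega(\sigma_\ell)=1$, we have $\pi(t_\ell)=t_\ell$ and
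$\pi(f_\ell)=\ell^2f_\ell$.

Let $F_\ell\in P$ be any lifts of $f_\ell\in A_x$, and put
$R=P/(Y_\ell F_\ell)$. The image of $F_\ell$ in $\bar A_y$ is $\ell^2f_\ell$. So
$\ell^{-2}F_\ell$ is congruent modulo $X$ to a lift of $f_\ell\in A_y$. Lemma
\ref{aty}, applied to these lifts, shows that the composite
$$\bar R\longrightarrow\bar A_x\overset{\pi}{\longrightarrow}\bar A_y$$
is an isomorphism. The first arrow is onto by Lemma \ref{gens}, so both are
isomorphisms. Let $J$ be the kernel of $R\to A_x$. Since $A_x$ has no
$X$-torsion, $J=XJ$, and so $J=0$. This proves Theorem \ref{equations}.\epf

\begin{cor}\label{smooth}
Let $x$ be a critical Eisenstein point of any weight $k\geq2$.\ps
i) $\CC$ is a complete intersection at $x$. Its tangent space there is
isomorphic to $\Sel$, of dimension $n+1$.\ps
ii) $\CC$ is singular at $x$ if and only if $k=2$ and one of the following
holds: $\psi\neq\tau$ and $\varepsilon(\ell)=1$ for some prime $\ell\mid N$; or
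$\psi=\tau$ and $N$ has at least two distinct prime factors.\ps
iii) $\kappa$ is \'etale at $x$ if and only if $\Sel\to H^1(G_p,\chi)$ is
injective. For $k=2$ this holds if and only if $\CC$ is smooth at $x$.
\end{cor}

\pf For $k\geq3$, $\Sel$ is a line, and Theorem \ref{tangent} shows that $A_x$
is a discrete valuation ring. For $k=2$, the $n$ relations of Theorem
\ref{equations} lie in the square of the maximal ideal of $P$, so the tangent
space has dimension $n+1$. This gives i) and ii). Part iii) follows from Theorem
\ref{tangent}, and from the equality $A_x=\Lambda$ when $k=2$ and $n=0$.\epf

\subsection{}\label{branches}
From now on $k=2$ and $A=A_x$. A {\it branch} is a quotient of $A$ by a minimal
prime. For $I\subset\Sigma'$, put
$$A_I=A/(f_\ell,\ \ell\in I;\ \ t_\ell,\ \ell\in\Sigma'\setminus I).$$

\begin{cor}\label{components}
Each $A_I$ is reduced of dimension one, and each branch is a quotient of exactly
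one $A_I$. For every $I\subset\Sigma'$, there is an irreducible component of
$\CC$ through $x$ whose classical cuspidal points near $x$ are special at the
primes of $I$, and principal series at those of $\Sigma'\setminus I$. In
particular at least $2^n$ irreducible components pass through $x$.
\end{cor}

\pf Let $\mathfrak q\subset P$ be the prime ideal of a branch. As $A$ is
reduced, the $n$ elements $Y_\ell F_\ell$ generate the maximal ideal of the
$n$-dimensional regular ring $P_{\mathfrak q}$. So none of them lies in
$\mathfrak q^2$, and exactly one of $Y_\ell$, $F_\ell$ lies in $\mathfrak q$.
The ring $A_I$ is a quotient of $A$ cut out of $P$ by $n$ equations. So it is a
complete intersection of dimension one. It is generically reduced, hence
reduced.

Take an irreducible component of $\CC$ containing a branch of $A_I$. For
$\ell\in\Sigma'$, the global function $f_\ell$ vanishes on it if and only if
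$\ell\in I$. At a classical cuspidal point near $x$ we have
$T_{|I_\ell}=2\psi$. By local-global compatibility \cite{Ca} and genericity of
the local components, $f_\ell$ vanishes at such a point if the form is special
at $\ell$, and does not vanish if it is principal series. No other type
occurs.\epf

{\bf Remarks:}\ps
\noindent i) Let $\psi$ and $\tau$ be the quadratic characters of discriminants
$-39$ and $-3$. Then $\varepsilon$ has conductor $13$ and $\varepsilon(3)=1$. So
for every $p\neq3,13$, the corresponding new Eisenstein series of weight two
gives a singular point on the eigencurve of its own level $117$.\ps
\noindent ii) Singular points occur already in prime tame level. Take $p=5$,
$N=11$, $\tau=1$, and $\psi$ quadratic of conductor $5$.

\section{Determination of the branches for generic levels}

\subsection{}
We fix $(2,\psi,\tau)$ and vary the level, writing $n(N)$ for $n$. By Corollary
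\ref{components}, the multiplicity of $\CC_N$ at $x$ is the sum of the
multiplicities of the $A_I$, and the degree of $\kappa$ is the sum of their
ranks. Both numbers are therefore at least $2^{n(N)}$. The multiplicity equals
$2^{n(N)}$ if and only if every $A_I$ is a discrete valuation ring. The degree
equals $2^{n(N)}$ if and only if $A_I=\Lambda$ for every $I$.

\begin{thm}\label{generic}
i) Suppose that $\CC_N$ has multiplicity $2^{n(N)}$ at $x$. Then $\CC_{Nr}$ has
multiplicity $2^{n(Nr)}$ at $x$ for all primes $r$ outside a set of density
zero.\ps
ii) If $\psi=\tau$, the same statement holds with the degree of $\kappa$ in
place of the multiplicity.
\end{thm}

The hypotheses hold when $n(N)=0$, and $n(Nr)=n(N)+1$ when $r\nmid Np$ and
$\varepsilon(r)=1$. So for every $n$ there are infinitely many levels with
exactly $2^n$ branches through $x$, all smooth.

For $g\in G$ with $\chi(g)\neq1$, let $\lambda_i(g)\in\OO_x$ be the eigenvalue
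of $\rho(g)$ lifting $\chi_i(g)$. For a tangent vector $v$ at $x$, consider the
logarithmic derivative
$$\phi_v(g)=\partial_v\log\big(\lambda_1(g)/\lambda_2(g)\big).$$
It is linear in $v$, and is a continuous class function of $g$. The formula for
$f_\ell$ makes sense for every $\ell\neq p$. When $\varepsilon(\ell)=1$, it
shows that the linear form $v\mapsto\partial_vf_\ell$ is a non-zero multiple of
$v\mapsto\phi_v(\Fr_\ell)$.

\begin{lemma}\label{density}
Let $v$ be a tangent vector at $x$ and let $\gamma\in E$, not both zero. The
primes $r$ with $\phi_v(\Fr_r)=\gamma\log_pr$ have density zero.
\end{lemma}

\pf We may assume $v\neq0$. Let $\bar b=b\bmod\m$. On $G'$, both $\bar b$ and
$c_v$ are non-zero homomorphisms to $E$. Conjugation by $G$ acts on them through
the distinct characters $\chi^{-1}$ and $\chi$, so they are linearly
independent. Choose $h_1,h_2\in G'$ with
$$e:=\bar b(h_1)c_v(h_2)-\bar b(h_2)c_v(h_1)\neq0,$$
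and let $h=h_1h_2h_1^{-1}h_2^{-1}$. Then $\bar\rho(h)=1$, $c_v(h)=0$ and
$\det\rho(h)=1$. Comparing upper left entries in $h_1h_2=h\,h_2h_1$ gives
$$v(\rho(h))=1+\eta\begin{pmatrix}e&*\\0&-e\end{pmatrix}.$$
The first-order variation of a simple eigenvalue is linear in the perturbation,
and $\bar\rho$ is upper triangular. Hence $\phi_v(gh^m)=\phi_v(g)+2me$ for
$m\in\Z$, whereas $\omega(gh^m)=\omega(g)$. So the set
$$\mathcal Z=\{g\in G:\ \chi(g)\neq1,\ \phi_v(g)=-\gamma\log_p\omega(g)\}$$
has infinitely many disjoint translates $\mathcal Zh^m$, and its Haar measure is
zero. Then $\mathcal Z\cup\ker\chi$ is closed, stable under conjugation and of
measure zero. The lemma follows from Chebotarev's theorem.\epf

\subsection{}
Let us prove i). Let $r\nmid Np$, and let $A'$ be the completed local ring of
$\CC_{Nr}$ at $x$. We lift $g_0$ to the commutator subgroup of
$\Gal(\overline\Q/\Q)$, and use the same $g_0$, $g_p$, $\sigma_\ell$ and
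$\ell_0$ at both levels. The inclusion of forms of level $N$ in forms of level
$Nr$ gives a homomorphism $A'\to A$ compatible with $X$, $T$ and $U_p$. Apply
Theorem \ref{equations} to $A'$, and then to $A$ with the induced lifts. If
$\varepsilon(r)\neq1$, we find $A'=A$. If $\varepsilon(r)=1$, then $t_r$ maps to
zero, and we find $A'/(t_r)=A$. In that case, for $I\subset\Sigma'$,
$$A'_I=A_I,\qquad A'_{I\cup\{r\}}/(t_r)=A_I/(f_r).$$
Apply Lemma \ref{density}, with $\gamma=0$, to a non-zero tangent vector of each
$A_I$. For $r$ outside a set of density zero, $f_r$ is a uniformizer of every
$A_I$. Then $t_r$ generates the maximal ideal of $A'_{I\cup\{r\}}$, which is
thus a discrete valuation ring.\epf

\subsection{}
Now let $\psi=\tau$, so that $\chi=\omega$. Corollary \ref{smooth} identifies
the tangent space with $\Sel=\Z[1/N]^*\otimes E$. Let $(v_\ell)_{\ell\in\Sigma}$
be the basis corresponding to the primes dividing $N$. For
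$v=\sum u_\ell v_\ell$, Lemma \ref{gens} and Theorem \ref{tangent} give
$$\partial_vt_\ell=0\iff u_\ell=0,\qquad
\partial_vX=0\iff\sum u_\ell\log_p\ell=0.$$
Define a matrix $\bM=(m_{ij})$, indexed by $\Sigma\cup\{p\}$, by
$$m_{\ell\ell'}=\phi_{v_{\ell'}}(\Fr_\ell),\qquad
m_{p\ell}=-m_{\ell p}=\log_p\ell,\qquad m_{pp}=0.$$
For $J\subset\Sigma\cup\{p\}$, let $\bM_J$ be the corresponding principal
submatrix.

\begin{lemma}\label{alt}
The matrix $\bM$ is alternating. The degree of $\kappa$ at $x$ is $2^n$ if and
only if $\bM_J$ is invertible for every $J$ of even cardinality.
\end{lemma}

\pf Write $v\circ\rho=(1+\eta\,\xi_v)\bar\rho$. Then $\xi_v$ is a cocycle with
values in $\mathrm{ad}\,\bar\rho$, and its lower left entry is $c_v$. Put
$\Delta(\xi)=\xi_{11}-\xi_{22}$. The pairing
$$(\xi,\xi')\mapsto[\xi,\xi']_{21}=\xi_{21}\Delta(\xi')-\Delta(\xi)\xi'_{21}$$
is equivariant with values in $E(1)$. So $v=\sum u_\ell v_\ell$ and
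$v'=\sum u'_\ell v_\ell$ give a class $\xi_v\cup\xi_{v'}\in H^2(G,E(1))$, whose
local invariants add up to zero.

Let $\ell\in\Sigma$. We can make $\bar\rho_{|G_\ell}$ diagonal by conjugating
with an upper unipotent matrix, which does not change lower left entries. Then
$\Delta(\xi_v)$ is an unramified homomorphism on $G_\ell$, with value
$\phi_v(\Fr_\ell)$ at $\Fr_\ell$. Up to a sign independent of $\ell$, the
invariant is thus $u_\ell\,\phi_{v'}(\Fr_\ell)+u'_\ell\,\phi_v(\Fr_\ell)$.

Suppose $\partial_vX=0$. By Lemma \ref{local}, and since $\delta$ is constant
modulo $X$, the cocycle $\xi_v$ is upper triangular on $G_p$ and $\Delta(\xi_v)$
is unramified. As $c_{v'}$ has valuation zero at $p$, the invariant at $p$
vanishes. So the hyperplane $\partial_vX=0$ lies in the radical of the quadratic
form
$$\Phi(v)=\sum_{\ell\in\Sigma}u_\ell\,\phi_v(\Fr_\ell).$$
A non-zero tangent vector of $A_\emptyset=\Lambda$ lies outside this hyperplane.
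On $A_\emptyset$ one of $t_\ell$, $f_\ell$ vanishes for each $\ell\in\Sigma$, so
this vector is isotropic. Hence $\Phi=0$, and $\bM$ is alternating.

The degree exceeds $2^n$ exactly when some $A_I/(X)$ has a non-zero tangent
vector. This means that there is a vector $u\neq0$ with
$$u_p=0,\qquad(\bM u)_p=0,\qquad u_\ell\,(\bM u)_\ell=0\ \ (\ell\in\Sigma').$$
Since $\Phi=0$, the last equation then holds for $\ell_0$ too. If $J$ is the
support of such a $u$, then $\bM_J$ and $\bM_{J\cup\{p\}}$ are both singular,
and one of them has even size. Conversely, the kernel of a singular $\bM_J$ of
even size has dimension at least two. On this kernel only one of the two
conditions at $p$ remains to be imposed, so it contains such a $u$.\epf

We can now prove ii). The matrix at level $Nr$ is obtained from $\bM$ by adding
one row and one column, with $m_{r\ell}=\phi_{v_\ell}(\Fr_r)$ and
$m_{rp}=-\log_pr$. Let $J\subset\Sigma\cup\{p\}$ have odd cardinality. The
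Pfaffian indexed by $J\cup\{r\}$ is
$$\sum_{i\in J}\pm\,\mathrm{Pf}(\bM_{J\setminus\{i\}})\,m_{ri}
=\phi_v(\Fr_r)-\gamma\log_pr,$$
where $(v,\gamma)$ does not depend on $r$. This pair is non-zero, by the
hypothesis and Lemma \ref{alt}. By Lemma \ref{density}, none of these finitely
many Pfaffians vanishes for $r$ outside a set of density zero. Lemma \ref{alt}
at level $Nr$ completes the proof of Theorem \ref{generic}.\epf

\begin{cor}
Let $x$ be the point attached to $E_2$, that is $\psi=\tau=1$, in level
$N=\ell_0\cdots\ell_n$. Here $\ell_0\neq p$ is any prime, and each further prime
$\ell_i$ avoids a suitable set of density zero depending on the previous ones.
Then $\CC$ has exactly $2^n$ branches at $x$, and each is \'etale over $\W$. The
sets of primes at which they are special are the subsets of
$\{\ell_0,\dots,\ell_n\}$ of odd cardinality, each occurring once.
\end{cor}

\pf The first assertion follows from Theorem \ref{generic} ii) by induction.
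Given a branch, let $J$ be the set of $\ell\in\Sigma$ such that $f_\ell$
vanishes on it. A non-zero tangent vector of the branch has support in $J$ and
lies in the kernel of $\bM_J$. So $|J|$ is odd by Lemma \ref{alt}. Finally, an
odd subset of $\Sigma$ is determined by its intersection with $\Sigma'$, and
every such intersection occurs by Corollary \ref{components}.\epf

It is natural to expect that $\kappa$ has degree exactly $2^n$ at every critical
Eisenstein point of weight two. We do not know whether exceptional primes occur
in Theorem \ref{generic}, nor whether its part ii) holds for $\psi\neq\tau$.

\end{document}
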